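\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,a4}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\Op}{\mathcal{F}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\indep}{\perp\!\!\!\perp}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Identification of Nonseparable Simultaneous Equations by Independence and Exclusion Restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} Brown (1983) and Roehrig (1988) claimed that a rank condition identifies nonlinear simultaneous equations whose errors are independent of the exogenous variables. Benkard and Berry (2006) found an error in the proofs and conjectured that classical exclusion restrictions may rescue key conclusions. We prove that they do for every smooth system, provided the error density avoids a nowhere dense set which depends only on the number $J$ of equations. Some exceptional set is unavoidable. No index structure, triangularity, completeness or large support is assumed. Two continuous and $J-2$ binary instruments can identify the whole system. The inverse problem is H\"older stable, and the slopes of smooth demand and supply curves can be estimated at the rate $n^{-1/2+\varepsilon}$.

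\vskip .2in
\noindent{\sl MSC 2020:} primary 62P20, secondary 62G05, 62G20, 14P10

\section{Introduction}

The subject of this paper is the system of $J\ge2$ simultaneous equations
\begin{subequations}\label{eq:model}
\begin{eqnarray}
&&U_j=r_j(Y,X),\qquad j=1,\dots,J,\\
&&U\indep X.\label{eq:indep}
\end{eqnarray}
\end{subequations}
The endogenous variables $Y\in\R^J$ and the exogenous variables $X\in\R^d$ are observed. The map $r$, which is invertible in $y$, and the density $f$ of $U$ are unknown. The components of $U$ may be dependent. Apart from smoothness, the only a-priori information is of the classical kind: certain variables do not appear in certain equations. The standard example is a market with a demand shifter and a cost shifter, see Section \ref{sec:examples}.

The theorems of \citet{Brown} and \citet{Roehrig} lead to two assertions about a second map $\tilde r$ which explains the same data:
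\begin{itemize}
\item[(A)] The reduced form is identified, i.e.\ $\tilde r=G\circ r$ with a map $G$ that does not depend on $x$.
\item[(B)] Under the classical rank condition the structural equations are identified, i.e.\ $\tilde r_j=g_j\circ r_j$ with strictly monotone functions $g_j$.
\end{itemize}
\citet{BB} showed that the proofs are incorrect and gave a counterexample to (A). They ended with the conjecture that classical exclusion restrictions may recover some of the key implications of the theorems. We take this informal conjecture in a strong form: do (A) and (B) hold in a model which is defined by exclusion restrictions alone?

Later work has obtained identification from additional structure. \citet{Matzkin08} characterized observational equivalence by a rank condition on a matrix and applied it to models with a residual index, $r_j(y,x)=\bar r_j(y)+x_j$. Estimators were given by \citet{Matzkin15}. The result closest to ours is that of \citet{BH}, who identify the index model from instruments of small support under mild conditions on $f$. \citet{DM} treat systems that are additively separable in $y$ and $x$. Triangular systems are covered by \citet{IN}, \citet{Torg}, \citet{DF} and \citet{Guns}, and \citet{BM} determine when a simultaneous system admits a control function. Finally, a single equation can be treated by instrumental quantile regression, see \citet{CH}, \citet{CIN} and \citet{CCLN}. This needs completeness assumptions. For global identification these concern a whole family of integral operators, indexed by the competing functions. To our knowledge, (A) and (B) have remained undecided for the general model, even for supply and demand.

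Our treatment of binary instruments and estimation is motivated by \citet{DFHJM}. For an additive regression model they write the independence of error and instrument as a nonlinear operator equation between densities. They show that this equation is more informative than a conditional moment, so that even a binary instrument can identify a function of a continuous regressor. Estimation then amounts to solving the equation with a noisy operator. A similar equation holds for the whole vector of residuals in \eqref{eq:model}. No variable is integrated out in this case, and their integral equation corresponds to a differential equation.

Two solutions of the differential equation produce a linear relation between the partial derivatives of $\ln f$. By the exclusion restrictions, its coefficients are built from functions of fewer variables. A count of Taylor coefficients shows that a typical density satisfies no relation of this kind. Such counts go back to Hilbert's remarks on his thirteenth problem \citep{Hilbert}. We call the resulting densities \emph{rigid}. They form an open and dense set, which depends neither on $r$ nor on the exclusion restrictions.

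Our main result, Theorem \ref{theo:main}, concerns systems with a rigid error density. It shows that (A) holds as soon as every equation excludes some variable and these variables are relevant. It also shows that (A) and (B) hold under the classical rank condition for the system, with no further assumption. The competing map $\tilde r$ need not be close to $r$, and its error density is arbitrary. Counterexamples show that one can dispense neither with a condition on $f$ nor with an exclusion in every equation. In this sense the conjecture is true for generic error distributions and false without that qualification.

Our second result concerns estimation. For the integral operators of \citet{DFHJM} smooth densities mean severe ill-posedness, and the rates are typically logarithmic. For the complete system we prove H\"older stability, with an exponent that tends to one as the smoothness increases.

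We proceed as follows. Section \ref{sec:examples} sets up the model and contains the counterexamples. Rigid densities are introduced in Section \ref{sec:rigid}, and the main results are stated in Section \ref{sec:results}. Section \ref{sec:revisited} applies them to supply and demand and to binary instruments. Section \ref{sec:mixtures} gives an explicit class of identifying densities. The main theorems are proved in the appendix.

\section{Examples}\label{sec:examples}

\subsection{Supply and demand}

Let $Q$ and $P$ be the logarithms of quantity and price, and consider
\begin{equation}\label{eq:market}
Q=\varphi_1(P,X_1,U_1),\qquad Q=\varphi_2(P,X_2,U_2),\qquad (U_1,U_2)\indep(X_1,X_2).
\end{equation}
Demand $\varphi_1$ and supply $\varphi_2$ have positive derivatives in their last arguments, and the equilibrium is unique. Solving for the errors gives $U_j=r_j(Y,X_j)$ with $Y=(Q,P)$. In the index model the slope of demand at a given point $(Q,P)$ must be the same in all markets, whatever the value of $X_1$. Model \eqref{eq:market} has no such restriction.

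\subsection{Systems with exclusion restrictions}

Let $\calX\subset\R^d$ be an open box, possibly very small, on which $X$ has a positive density. Put $\Omega:=\R^J\times\calX$. We write $v=(y,x)$ for its points and $\partial_l$ for the derivative with respect to $v_l$. We fix sets $E_1,\dots,E_J\subset\{1,\dots,J+d\}$ of excluded variables, which may be endogenous or exogenous.

A \emph{structure} $S=(r,f)$ consists of a smooth positive probability density $f$ on $\R^J$ and a smooth map $r:\Omega\to\R^J$ such that each $r(\cdot,x)$ is a diffeomorphism of $\R^J$ and
\begin{equation}\label{eq:exclusion}
\partial_l r_j\equiv0\qquad\text{for all } l\in E_j,\ j=1,\dots,J.
\end{equation}
Smooth means $C^\infty$. We set $A:=\partial r/\partial y$, $D:=\det A$ and $L:=\ln f$. The conditional density of $Y$ given $X=x$ is
\begin{equation}\label{eq:p}
p(y,x)=f(r(y,x))\,|D(y,x)|.
\end{equation}
Objects belonging to a second structure $\tilde S$ carry a tilde. The two structures are observationally equivalent if $p=\tilde p$.

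\subsubsection{Operator equations}

Let $r^{-1}(\cdot,x)$ be the inverse of $r(\cdot,x)$, i.e.\ the reduced form. Its derivative with respect to $x_k$, evaluated at $u=r(y,x)$, is
\[
V_k(y,x):=-A(y,x)^{-1}\partial_{x_k}r(y,x).
\]
This is the effect of $x_k$ on the outcome of a unit observed at $(y,x)$. We call $V=(V_1,\dots,V_d)$ the \emph{response field}. For two structures the diffeomorphisms $G_x(u):=\tilde r(r^{-1}(u,x),x)$ satisfy
\begin{equation}\label{eq:G}
\partial_{x_k}G_x(u)=\big[\tilde A\,(V_k-\tilde V_k)\big](r^{-1}(u,x),x).
\end{equation}
Since $\calX$ is connected, assertion (A) is equivalent to $V=\tilde V$.

As in \citet{DFHJM}, we express \eqref{eq:indep} by requiring that the conditional density of the residual,
\[
p(r^{-1}(u,x),x)\,|\det\partial_u r^{-1}(u,x)|,
\]
be the same for all $x$. Differentiation with respect to $x$ removes the unknown common value $f(u)$. Indeed, for $g\in C_c^\infty(\R^J)$,
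\[
\partial_{x_k}\int g(y)p(y,x)\,dy=\partial_{x_k}\int g(r^{-1}(u,x))f(u)\,du=\int\nabla g\cdot V_k\,p\,dy .
\]
Hence $\partial_{x_k}p+\dv_y(pV_k)=0$. With $\ell:=\ln p$ this reads
\begin{equation}\label{eq:opeq}
\partial_{x_k}\ell+V_k\cdot\nabla_y\ell+\dv_yV_k=0,\qquad k=1,\dots,d.
\end{equation}
This is the continuity equation. Relations of this form underlie the work of \citet{Matzkin08,Matzkin15} and \citet{BKM}. By itself \eqref{eq:opeq} determines $pV_k$ only up to a divergence-free field. The question is whether \eqref{eq:exclusion} removes this freedom.

\subsubsection{Identification}

Equation $j$ satisfies the \emph{rank condition} at $v$ if the vectors $\partial_lr(v)$, $l\in E_j$, span a space of dimension $J-1$. By \eqref{eq:exclusion} this space is then $e_j^\perp$, where $e_j$ is the $j$th unit vector. For linear $r$ this is the textbook condition.

For the reduced form less is needed. We call $v$ a \emph{regular point} if there is a set $T$ of indices such that
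\begin{equation}\label{eq:regular}
T\cap E_j\ne\emptyset\ \text{ for all } j,\qquad (\partial_lr(v))_{l\in T}\ \text{ is linearly independent.}
\end{equation}
Then $2\le|T|\le J$, because $\partial_lr=0$ if $l$ lies in all $E_j$. Both conditions are open in $v$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item If all equations satisfy the rank condition at $v$, then $v$ is regular.
\item Let all $E_j$ be nonempty, and let no variable be excluded from all equations. Then $v$ is regular unless the Jacobian of $r$ at $v$ lies in a proper algebraic subset of the space of matrices with the zero pattern \eqref{eq:exclusion}.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Put $e_{J+1}:=e_1$. Each $e_{j+1}$ is a linear combination of the $\partial_lr(v)$, $l\in E_j$. Expanding $\det(e_2,\dots,e_{J+1})\ne0$ multilinearly, we find $l_j\in E_j$ with $\det(\partial_{l_1}r(v),\dots,\partial_{l_J}r(v))\neq0$. Take $T=\{l_1,\dots,l_J\}$.

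2. Let $T$ be minimal among the sets which meet all $E_j$. Then $|T|\ge2$, and for each $l\in T$ there is $j(l)$ with $E_{j(l)}\cap T=\{l\}$. The matrix $(\partial_{l'}r_{j(l)})_{l,l'\in T}$ has zero diagonal and unrestricted entries elsewhere. Its determinant is a nonzero polynomial in these entries, as a cyclic permutation matrix shows.
\end{proof}

The next two examples mark the limits of any positive result.

\paragraph{Example 1.} Exclusion restrictions and the rank condition do not imply (A) or (B) for all densities. Let $J=d=2$ and $\calX=(-1,1)^2$. Take a smooth distribution function $F$ whose density is positive everywhere and constant on $[-2,2]$. Let $f$ be standard normal, let $\Phi$ be the standard normal distribution function, and put
\[
r_j(y,x):=\Phi^{-1}(F(y_j-x_j)),\qquad j=1,2.
\]
The exclusions are those of \eqref{eq:market}, and both rank conditions hold everywhere. The density $p(y,x)=F'(y_1-x_1)F'(y_2-x_2)$ is constant for $|y|\le1$.

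Let $\Psi$ rotate $y$ by the angle $\varepsilon\chi(|y|^2)$, where $\chi$ is smooth, equals one near $0$ and vanishes on $[1,\infty)$. Then $\Psi$ preserves area and the unit disc, and it is the identity outside the disc. Hence $\tilde r(y,x):=r(\Psi(y),x)$ and $\tilde f:=f$ form a structure with $\tilde p=p$. Near $y=0$ the level lines of $\tilde r_j$ are rotated against those of $r_j$, and $\tilde V\ne V$. With $y=(Q+P,Q-P)$ and small $\varepsilon\neq0$, demand slopes downward and supply upward in both structures. Measure preserving rotations are also the mechanism in the counterexample of \citet{BB}.

\paragraph{Example 2.} Let $E_J=\emptyset$. We claim that for every structure $S$ and every compact $K\subset\Omega$ there is a structure with $\tilde p=p$ near $K$ and $\tilde V\ne V$ at each point of $K$. Choose $\chi\in C_c^\infty(\R^J)$ equal to one near $r(K)$, and let $H_t$ be the flow of the vector field $\chi e_J/f$. It changes only the last coordinate. Thus $\tilde r:=H_{\varepsilon x_1}\circ r$ and $\tilde f:=f$ form a structure. Near $r(K)$ we have $\dv(\chi e_J)=0$, so $f(H_t(u))\det H_t'(u)=f(u)$ there for small $t$. For small $\varepsilon\neq0$ this gives $\tilde p=p$ near $K$, while $\tilde V_1\ne V_1$ on $K$ by \eqref{eq:G}.

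An unrestricted equation can also destroy identification from the full distribution. Let $J=2$, $d=1$, $\calX=(-1,1)$, and exclude only $x$ from the first equation. Let $f$ be any positive density in the Schwartz class, with marginal and conditional distribution functions $F_1$ and $F_{2|1}$. Put $r_1:=F_1^{-1}(F(y_1))$ and $r_2:=F_{2|1}^{-1}(F(y_2-x)\,|\,r_1)$. The first equation satisfies the rank condition and $p=F'(y_1)F'(y_2-x)$. The map $\Psi$ from Example 1 shows that this equation is not identified.

\subsubsection{Binary instruments}

For $J\ge3$ we also consider the system
\begin{equation}\label{eq:binary}
U_1=r_1(Y,X_1),\qquad U_2=r_2(Y,X_2),\qquad U_j=r_j(Y,W_j),\quad j=3,\dots,J.
\end{equation}
Here $(X,W)$ is independent of $U$ and has a positive density on $\calX\times\{0,1\}^{J-2}$. For each value $w$ of $W$ we obtain a map $r^w$ on $\Omega$, and we assume that $(r^w,f)$ is a structure. Signs are normalized by $\partial r_j/\partial y_j>0$ in all systems of this form. There are $J$ continuous endogenous variables, but only two continuous instruments. This system is treated in Section \ref{sec:revisited}.

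\section{Rigidity in terms of Taylor coefficients}\label{sec:rigid}

This section introduces the condition on $f$. We use the following facts on semialgebraic sets, see \citet[Chapters 2 and 9]{BCR}. Polynomial images and closures of semialgebraic sets are semialgebraic, and neither operation increases the dimension. If all fibres of a semialgebraic map have dimension at most $k$, then the dimension of its domain exceeds that of its image by at most $k$. Every semialgebraic set is a finite union of smooth submanifolds.

\subsection{Reducible functions}

Let $m\ge2$. A function of $z\in\R^m$, defined near $0$, is \emph{reducible of rank $R$} if it has the form
\[
\sum_{i=1}^R\prod_{l=1}^m a_{il}(z),\qquad a_{il}\text{ smooth and independent of } z_l.
\]
Zero terms are allowed. For $m=2$ these are the kernels of rank at most $R$.

Let $\calP_m$ be the space of polynomials of degree at most $\nu$ in $m$ variables. Write $[g]\in\calP_m$ for the Taylor polynomial of $g$ at $0$. The polynomials in $\calP_m$ which omit a given variable form a subspace of dimension $q_m:=\binom{\nu+m-1}{m-1}$.

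Let $\calS_m\subset\calP_m$ be the closure of the set of all $[g]$ with $g$ reducible of rank $R$. Since $[g]$ is a polynomial function of the $[a_{il}]$, the set $\calS_m$ is a closed semialgebraic cone, and
\begin{equation}\label{eq:dims}
\dim\calS_m\le Rm\,q_m,\qquad\text{whereas}\qquad \dim\calP_m=\Big(1+\frac\nu m\Big)q_m .
\end{equation}
For large $\nu$ the reducible functions therefore fill only a thin part of $\calP_m$.

\subsection{Impact on simultaneous equations}

For $v\in\Omega$ and $T=\{l_1,\dots,l_m\}$, the \emph{$T$-slice} of a function $g$ at $v$ is the function $z\mapsto g(v+z_1e_{l_1}+\dots+z_me_{l_m})$.

\begin{lemma}\label{lem:relation}
There is an integer $R$, depending only on $J$, with the following property. For two structures and $k\le d$ put $\Delta:=\tilde V_k-V_k$ and
\[
b:=D\tilde D^2A\Delta,\qquad b_0:=\tilde D^2\dv_y(D\Delta),\qquad h:=D\tilde D^2(\partial_{x_k}+\tilde V_k\cdot\nabla_y)(\ell-\tilde\ell).
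\]
Then
\begin{equation}\label{eq:relation}
b_0+\sum_{j=1}^J b_j\,(\partial_jL)\circ r=h\qquad\text{on }\Omega .
\end{equation}
If $|T|\geq2$ and $T$ meets every $E_j$, then all $T$-slices of $b_0,b_1,\dots,b_J$ are reducible of rank $R$.
\end{lemma}

\begin{proof}
Subtracting the equations \eqref{eq:opeq} for the two structures gives
\[
\Delta\cdot\nabla_y\ell+\dv_y\Delta=(\partial_{x_k}+\tilde V_k\cdot\nabla_y)(\ell-\tilde\ell).
\]
By \eqref{eq:p} we have $\nabla_y\ell=A^\top(\nabla L)\circ r+\nabla_yD/D$. Multiplication by $D\tilde D^2$ yields \eqref{eq:relation}.

With the adjugate matrices of $A$ and $\tilde A$ we can write
\[
\xi:=D\tilde D\Delta=\tilde D\operatorname{adj}(A)\,\partial_{x_k}r-D\operatorname{adj}(\tilde A)\,\partial_{x_k}\tilde r,
\]
\[
b=\tilde DA\xi,\qquad b_0=\tilde D\dv_y\xi-\xi\cdot\nabla_y\tilde D .
\]
Hence $b_0,\dots,b_J$ are polynomials in first and second derivatives of the $r_j$ and $\tilde r_j$, and these polynomials depend only on $J$. Let $R$ bound the number of monomials in each of them. Every derivative of $r_j$ or $\tilde r_j$ is independent of the variables in $E_j$. On a $T$-slice each factor of a monomial therefore omits some $z_l$. Grouping the factors by such an omitted variable gives the required form.
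\end{proof}

For observationally equivalent structures $h=0$, so that $\tilde f$ does not appear in \eqref{eq:relation}. Moreover, $b$ vanishes exactly where $\Delta$ does. It remains to exclude relations \eqref{eq:relation} with $h=0$ and $b\ne0$.

\subsection{Rigid densities}

From now on $R$ is the integer from Lemma \ref{lem:relation}, and
\[
\nu:=J^2\big(1+(J+1)R\big).
\]
Let $\calQ$ be the space of polynomials of degree at most $\nu+1$ in $J$ variables. For $2\le m\le J$ let $\calI_m$ be the set of all $\rho\in\calP_m^J$ such that $\rho(0)=0$, the matrix $\rho'(0)$ has rank $m$, and each component $\rho_j$ omits at least one variable. This set is semialgebraic and locally closed, and $\dim\calI_m\le Jq_m$.

For $\lambda\in\calQ$, $\rho\in\calI_m$ and $\beta=(\beta_0,\dots,\beta_J)\in\calS_m^{J+1}$ define
\[
\calE(\lambda,\rho,\beta):=\Big[\beta_0+\sum_{j=1}^J\beta_j\,(\partial_j\lambda)\circ\rho\Big]\in\calP_m,\qquad \beta^\circ:=(\beta_1(0),\dots,\beta_J(0)).
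\]
Let $\Sigma\subset\calQ$ be the closure of the set of all $\lambda$ for which $\calE(\lambda,\rho,\beta)=0$ for some $m$, $\rho$ and $\beta$ with $\beta^\circ\ne0$. It depends only on $J$.

A smooth function $L$ on $\R^J$ is \emph{rigid} if, for every $u\in\R^J$, the Taylor polynomial of degree $\nu+1$ of $L(u+\cdot)$ lies outside $\Sigma$. A density $f$ is rigid if $\ln f$ is. Adding a constant to $L$ does not affect rigidity, so the normalization of $f$ plays no role.

\begin{proposition}\label{prop:generic}
The set $\Sigma$ is semialgebraic and has codimension greater than $J$. Consequently:
\begin{enumerate}
\item The rigid functions are open and dense in $C^\infty(\R^J)$ with the Whitney topology.
\item For every smooth positive density $f_0$ and Lebesgue almost every $\theta\in\calQ$, the density proportional to $f_0(u)\exp\big(\theta(u)e^{-|u|^2}\big)$ is rigid.
\end{enumerate}
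\end{proposition}

\begin{proof}
Fix $m$, $\rho$ and $\beta$ with $\beta^\circ\neq0$. We first show that the affine map $\lambda\mapsto\calE(\lambda,\rho,\beta)$ is onto $\calP_m$. Since $\rho$ is an immersion at $0$, it has a smooth local left inverse $\pi$. The vector field $(\beta_j\circ\pi)_{j=1}^J$ does not vanish at $0$. Given $g\in\calP_m$, integration along its flow lines gives a smooth function $\bar\lambda$ near $0$ with
\[
\sum_{j=1}^J(\beta_j\circ\pi)\,\partial_j\bar\lambda=(g-\beta_0)\circ\pi .
\]
Its Taylor polynomial $\lambda\in\calQ$ satisfies $\calE(\lambda,\rho,\beta)=g$.

Thus for each such pair $(\rho,\beta)$ the solutions $\lambda$ of $\calE=0$ form an affine subspace of codimension $\dim\calP_m$. By \eqref{eq:dims} the pairs range over a semialgebraic set of dimension at most $(J+(J+1)Rm)q_m$. We project the set of all solutions $(\lambda,\rho,\beta)$ to $\calQ$ and take the closure. The result has codimension at least
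\[
\Big(1+\frac\nu m-J-(J+1)Rm\Big)q_m\ \ge\ q_m\ \ge\ \nu+1\ >\ J,
\]
where we used $2\le m\le J$ and the choice of $\nu$. The set $\Sigma$ is the union of these sets over $m$.

1. The set $\R^J\times\Sigma$ is closed in the space of $(\nu+1)$-jets, which gives openness. It is a finite union of submanifolds of codimension greater than $J$. By Thom's transversality theorem \citep[Chapter II, Theorem 4.9]{GG}, the functions whose jets avoid such a submanifold form a residual set. Residual sets are dense in the Whitney topology.

2. For fixed $u$, the Taylor polynomial at $u$ of $\ln f_0+\theta e^{-|\cdot|^2}$ is an affine bijective function of $\theta\in\calQ$, and it depends smoothly on $u$. Hence the exceptional $\theta$ form a smooth image of $\R^J\times\Sigma$. As $J+\dim\Sigma<\dim\calQ$, this image is a null set.
\end{proof}

\section{Identification and convergence results}\label{sec:results}

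The two theorems of this section are proved in Appendix \ref{sec:proof}.

\begin{theorem}\label{theo:main}
Let $S=(r,f)$ be a structure with a rigid density $f$, and let $\tilde S$ be any structure.
\begin{enumerate}
\item If $p=\tilde p$ near a regular point $v$ of $S$, then $V(v)=\tilde V(v)$.
\item If $p=\tilde p$ on $\Omega$ and the regular points of $S$ are dense, then $\tilde r=G\circ r$ with a diffeomorphism $G$ of $\R^J$. If in addition equation $j$ of $S$ satisfies the rank condition on a dense set, then $\tilde r_j=g_j\circ r_j$ with a diffeomorphism $g_j$ of $\R$.
\item If $p=\tilde p$ on $\Omega$ and every equation of $S$ satisfies the rank condition on a dense set, then $\tilde r_j=g_j\circ r_j$ for all $j$, and $\tilde f$ is the density of $(g_1(U_1),\dots,g_J(U_J))$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item The functions $g_j$ only relabel the errors. They cannot be identified without a normalization, so part 3 is the strongest possible conclusion.
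\item Genericity concerns $f$ alone. One set of densities serves all maps $r$, including linear ones, and all patterns of exclusions.
\item Suppose that every variable appears in some equation. Part 1, Lemma \ref{lem:regular} and Example 2 then give a dichotomy. If all $E_j$ are nonempty, $V(v)$ is generically determined by $p$ on an arbitrarily small neighborhood of $v$. If some $E_j$ is empty, it is never determined by $p$ on a compact set.
\item Example 1 shows that some densities must be excluded. Rigidity is sufficient, and we do not claim that it is necessary. Normal densities and product densities are not rigid, since for $\rho=(z_1,z_2,0,\dots,0)$ the function $(\partial_1\lambda)\circ\rho$ is reducible. In particular, we do not decide whether \eqref{eq:market} is always identified under correlated normal errors.
\end{enumerate}

We turn to estimation. Let $K\subset\Omega$ be a compact box with nonempty interior, and write $\|\cdot\|_s$ for the norm of $C^s(K)$. For an integer $s$ and $B\geq1$ let $\mathfrak B=\mathfrak B(s,B)$ be the set of structures with
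\[
\|r\|_{s+1}\le B,\qquad\|\ln p\|_s\le B,\qquad |D|\ge1/B\ \text{ on }K.
\]
Given an estimator $\widehat p_n$ of $p$ on $K$, define the noisy operator $\widehat\Op_n(\tilde S):=\tilde p-\widehat p_n$. For a sequence $\delta_n>0$ choose $\widehat S_n\in\mathfrak B$ with
\begin{equation}\label{eq:estimator}
\|\widehat\Op_n(\widehat S_n)\|_0\le\inf_{\tilde S\in\mathfrak B}\|\widehat\Op_n(\tilde S)\|_0+\delta_n ,
\end{equation}
and let $\widehat V_n$ be its response field. Since $C(K)$ is separable, $\widehat S_n$ can be chosen measurably from a countable subset of $\mathfrak B$.

\begin{theorem}\label{theo:rates}
There is a number $\kappa$, depending only on $J$, such that the following holds for all $s>\kappa$. Let the true structure belong to $\mathfrak B(s,B)$, let its density be rigid, and let all points of $K$ be regular. If $\|\widehat p_n-p\|_0=O_p(\delta_n)$, then
\[
\|\widehat V_n-V\|_0=O_p\big(\delta_n^{1-\kappa/s}\big).
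\]
\end{theorem}

\begin{corollary}\label{cor:rates}
Let $f$ be rigid and let all points of $K$ be regular. Suppose that $n$ independent copies of $(Y,X)$ are observed, and that the densities of $X$ and $(Y,X)$ are smooth and bounded. For each $\varepsilon>0$ there is $s$ such that, for all sufficiently large $B$, the estimator \eqref{eq:estimator} based on kernel density estimators satisfies
\[
\|\widehat V_n-V\|_0=O_p\big(n^{-1/2+\varepsilon}\big).
\]
\end{corollary}

\begin{proof}
Let $\widehat p_n$ be the ratio of kernel estimators of the densities of $(Y,X)$ and $X$. Use compactly supported piecewise polynomial product kernels of order $s$ and the bandwidth $\eta_n=(\ln n/n)^{1/(2s+J+d)}$. On $K$ the bias is $O(\eta_n^s)$, and the stochastic error is uniformly $O_p((\ln n/(n\eta_n^{J+d}))^{1/2})$ by \citet{GiGu}. So Theorem \ref{theo:rates} applies with $\delta_n=(\ln n/n)^{s/(2s+J+d)}$. Now take $s$ large.
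\end{proof}

These results show that the problem is only mildly ill-posed. They do not provide a practical algorithm. The numbers $\nu$ and $\kappa$ in our proof are large, the constants depend on the true structure, and the minimization in \eqref{eq:estimator} is not convex. We make no claim about the convergence of Newton-type methods for it.

\section{Examples revisited}\label{sec:revisited}

In model \eqref{eq:market} the two rank conditions say that $\partial\varphi_1/\partial x_1\neq0$ and $\partial\varphi_2/\partial x_2\ne0$. Thus for rigid $f$ both curves are identified, up to a relabeling of the errors, whenever each shifter moves its own curve on a dense set.

A change of $x_2$ moves a market along its demand curve. Writing $V_k=(V_k^Q,V_k^P)$, we obtain
\[
\frac{\partial\varphi_1}{\partial P}=\frac{V_2^Q}{V_2^P},\qquad\text{and similarly}\qquad \frac{\partial\varphi_2}{\partial P}=\frac{V_1^Q}{V_1^P}.
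\]
At a regular point $V_k\ne0$, and $V_k^Q$ is a multiple of $V_k^P$, so the denominators do not vanish. Therefore both slopes can be estimated uniformly on $K$ at the rate of Corollary \ref{cor:rates}.

In Example 1 of \citet{DFHJM} a binary instrument identifies because it changes the dependence between regressor and error. In \eqref{eq:binary} it has to change the direction of the gradient of its equation.

\begin{corollary}\label{cor:binary}
In system \eqref{eq:binary} let $f$ be rigid, and let $\partial_{x_1}r_1$ and $\partial_{x_2}r_2$ have no zeros. Assume that for every $w$ and every $i\ge3$
\begin{equation}\label{eq:binrank}
\nabla_yr_i(y,1-w_i)\notin\operatorname{span}\{\nabla_yr_j(y,w_j):j\ge3\}
\end{equation}
on a dense set of $y$. Then every observationally equivalent system of the form \eqref{eq:binary} satisfies $\tilde r_j=g_j\circ r_j$ for all $j$, with increasing functions $g_j$ which do not depend on $w$.
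\end{corollary}

\begin{proof}
For each $w$ all points are regular, with $T$ consisting of $x_1$ and $x_2$. Theorem \ref{theo:main} gives $\tilde r^w=G^w\circ r^w$. For $k=1,2$ the vector $\partial_{x_k}r^w$ is a nonzero multiple of $e_k$, and $\tilde r_j$ does not depend on $x_k$ if $j\ne k$. Hence $\partial_kG_j^w=0$ for $j\neq k$.

Now let $i\ge3$, and let $w$ and $w'$ differ only in the coordinate $w_i$. For $j\ne i$ we have $G_j^w\circ r^w=G_j^{w'}\circ r^{w'}$, because both sides equal $\tilde r_j$. The operator $\partial_{x_k}+V_k^w\cdot\nabla_y$ annihilates $r^w$, and so it annihilates all components of $r^{w'}$ except the $i$th. Applying it gives
\[
0=\big(\partial_iG_j^{w'}\circ r^{w'}\big)\;V_k^w\cdot\nabla_yr_i(y,1-w_i),\qquad k=1,2.
\]
The vectors $V_1^w$ and $V_2^w$ are linearly independent and orthogonal to the span in \eqref{eq:binrank}. Thus they span its orthogonal complement. On a dense set at least one of the two scalar products is therefore nonzero. By continuity $\partial_iG_j^{w'}=0$.

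Since $w'$ is arbitrary, $G_j^w(u)=g_j^w(u_j)$ for all $j$ and $w$. The function $g_j^w$ is increasing by the sign normalization, and it maps the law of $U_j$ to that of $\tilde U_j$. These laws have positive densities and do not depend on $w$, so they determine $g_j^w$.
\end{proof}

Condition \eqref{eq:binrank} holds, for instance, for almost all coefficient vectors if the functions $r_j(\cdot,0)$ and $r_j(\cdot,1)$, $j\geq 3$, are linear.

\section{Normal mixtures}\label{sec:mixtures}

Proposition \ref{prop:generic} does not exhibit a particular rigid density. If two equations have their own shifters, the conclusions of Theorem \ref{theo:main} can be verified for explicit densities. The following conditions hold for almost every normal mixture with at least $J+1$ components. For supply and demand three components suffice.

\begin{proposition}\label{prop:mixtures}
Let $x_1$ be excluded from all equations but the first and $x_2$ from all but the second, and let $\partial_{x_1}r_1\,\partial_{x_2}r_2\ne0$ on a dense set. Let $f=\sum_{i=0}^I\alpha_if_i$, where $\alpha_i>0$ and $f_i$ is the normal density with mean $\mu_i$ and covariance matrix $\Lambda_i^{-1}$. Assume that the entries $(\Lambda_i)_{12}$ are pairwise distinct and that the vectors $\Lambda_i\mu_i-\Lambda_0\mu_0$ span $\R^J$. Then $p=\tilde p$ implies $V=\tilde V$. Hence parts 2 and 3 of Theorem \ref{theo:main} and Corollary \ref{cor:binary} hold with this $f$ in place of a rigid density.
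\end{proposition}

\begin{proof}
The vectors $\nabla\ln f_i(u)-\nabla\ln f_0(u)$ span $\R^J$ at $u=0$. As they are affine in $u$, they do so on an open dense set. Suppose that $V_k\ne\tilde V_k$ for some $k$. Since $r$ is an open map, there is a point $v$ at which $b\ne0$ and $\partial_{x_1}r_1\,\partial_{x_2}r_2\ne0$, and for which $r(v)$ lies in this open dense set.

Freeze all variables except $x_1$ and $x_2$. On this slice $r_3,\dots,r_J$ are constant. Near $v$ we may use $u_1=r_1$ in place of $x_1$ and $u_2=r_2$ in place of $x_2$, which preserves reducibility. Put $\gamma_i:=-(\Lambda_i)_{12}$. Multiplying \eqref{eq:relation} by $f$ we obtain
\begin{equation}\label{eq:exp}
\sum_{i=0}^IC_i(u_1,u_2)\,e^{\gamma_iu_1u_2}=0,\qquad C_i:=\alpha_if_ie^{-\gamma_iu_1u_2}\,(b_0+b\cdot\nabla\ln f_i).
\end{equation}
By Lemma \ref{lem:relation} each $C_i$ is a finite sum $\sum_{l=1}^{M_i}a_{il}(u_1)c_{il}(u_2)$. If all $C_i$ vanished at $v$, then $b(v)$ would be orthogonal to a spanning set. So there is an open rectangle on which some $C_i$ has no zero.

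Among its open subrectangles and all representations on them, choose one for which $M:=\sum_iM_i$ is minimal. Then $M\ge1$, and for each $i$ the functions $c_{il}$ are linearly independent on every subinterval. Relabel the components so that $\gamma_0<\dots<\gamma_I$. We can choose points $t_1<\dots<t_M$, divided into consecutive blocks of sizes $M_0,\dots,M_I$, such that the matrix of the values of the $c_{il}$ on the $i$th block is nonsingular. Consider the $M\times M$ determinant
\[
\Gamma(u_1):=\det\big(c_{il}(t_q)\,e^{\gamma_iu_1t_q}\big)_{(i,l),\,q}.
\]
The vector $(a_{il}(u_1))$ is nonzero, so \eqref{eq:exp} shows that $\Gamma$ vanishes on an interval. Being entire, it vanishes identically.

On the other hand, Laplace expansion writes $\Gamma$ as a sum over all assignments $q\mapsto i(q)$ of the points to blocks of sizes $M_i$. Each term is a constant times $\exp(u_1\sum_q\gamma_{i(q)}t_q)$. Exchanging two points which are assigned in the wrong order strictly increases $\sum_q\gamma_{i(q)}t_q$. Thus this sum has its unique maximum at the consecutive blocks, and the corresponding constant is nonzero. Hence $\Gamma(u_1)\ne0$ for large $u_1$, a contradiction.

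The last assertion holds because the proofs of the cited statements use rigidity only to obtain $V=\tilde V$.
\end{proof}

\appendix
\section{Proof of the main theorems}\label{sec:proof}

We first translate \eqref{eq:relation} into Taylor polynomials. Let $v$ be a regular point of $S$, let $T$ be as in \eqref{eq:regular}, and put $m=|T|$. Fix a second structure and $k\le d$, and use the notation of Lemma \ref{lem:relation}. We introduce:
\begin{itemize}
\item $\lambda_v\in\calQ$, the Taylor polynomial of $L(r(v)+\cdot)$;
\item $\rho_v\in\calP_m^J$, the Taylor polynomial of the $T$-slice of $r-r(v)$ at $v$;
\item $\beta_v\in\calP_m^{J+1}$ and $h_v\in\calP_m$, the Taylor polynomials of the $T$-slices of $(b_0,b)$ and $h$ at $v$.
\end{itemize}
By \eqref{eq:exclusion} and \eqref{eq:regular} we have $\rho_v\in\calI_m$. Lemma \ref{lem:relation} gives $\beta_v\in\calS_m^{J+1}$ and
\begin{equation}\label{eq:jets}
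\calE(\lambda_v,\rho_v,\beta_v)=h_v,\qquad\beta_v^\circ=b(v).
\end{equation}
The statistical result rests on the following deterministic estimate.

\begin{lemma}\label{lem:stability}
There is $\kappa$, depending only on $J$, with the following property. Let $s>\kappa$, let $S\in\mathfrak B(s,B)$ have a rigid density, and let all points of $K$ be regular for $S$. Then there is a constant $C$ such that
\[
\|\tilde V-V\|_0\le C\,\|\tilde p-p\|_0^{1-\kappa/s}\qquad\text{for all }\tilde S\in\mathfrak B(s,B).
\]
\end{lemma}

\begin{proof}
Polynomials are measured by the Euclidean norm of their coefficients. The constants $C$ may depend on $S$, $K$, $s$ and $B$, but not on $\tilde S$.

\emph{Step 1: an inequality for Taylor polynomials.} We use the following form of the \L ojasiewicz inequality \citep[Theorem 2.6.6]{BCR}. Let $\phi$ and $\psi$ be continuous semialgebraic functions on a locally closed semialgebraic set, and let $\psi$ vanish wherever $\phi$ does. Then $\psi^N=c\,\phi$ for some integer $N\geq1$ and some continuous function $c$.

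We apply this on $(\calQ\setminus\Sigma)\times\calI_m\times\calS_m^{J+1}$ with $\phi=|\calE|$ and $\psi=|\beta^\circ|$. The hypothesis holds by the definition of $\Sigma$. The exponent can always be increased, so one $N$ serves all $m\leq J$, and it depends only on $J$. If $(\lambda,\rho)$ ranges over a compact subset of $(\calQ\setminus\Sigma)\times\calI_m$ and $|\beta|=1$, then $c$ is bounded. Since $\calS_m$ is a cone and $\calE$ is linear in $\beta$, we obtain for such $(\lambda,\rho)$ that
\begin{equation}\label{eq:loj}
|\beta^\circ|^N\le C\,|\calE(\lambda,\rho,\beta)|\,|\beta|^{N-1}\qquad\text{for all }\beta\in\calS_m^{J+1}.
\end{equation}
We put $\kappa:=N(\nu+1)$.

\emph{Step 2: an inequality for functions.} Cover $K$ by finitely many compact subsets, on each of which \eqref{eq:regular} holds with a fixed $T$. On each of them $(\lambda_v,\rho_v)$ is continuous in $v$. As $f$ is rigid, it ranges over a compact subset of $(\calQ\setminus\Sigma)\times\calI_m$, which does not depend on $\tilde S$. Since $s\ge\nu+1$, the definitions of $b$, $b_0$, $h$ and $\mathfrak B$ give
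\[
|\Delta(v)|\le C|b(v)|,\qquad|\beta_v|\le C\|\Delta\|_{\nu+1},\qquad|h_v|\le C\|\ell-\tilde\ell\|_{\nu+1}
\]
for all $v\in K$. With \eqref{eq:jets} and \eqref{eq:loj} it follows that
\begin{equation}\label{eq:prestab}
\|\Delta\|_0^N\le C\,\|\ell-\tilde\ell\|_{\nu+1}\,\|\Delta\|_{\nu+1}^{N-1}.
\end{equation}

\emph{Step 3: interpolation.} Let $\tau:=(\nu+1)/s$ and $\delta:=\|\tilde p-p\|_0$. On the box $K$ we have the interpolation inequality $\|g\|_{\nu+1}\le C\|g\|_0^{1-\tau}\|g\|_s^\tau$ \citep{Nirenberg}. By the definition of $\mathfrak B$ the norms $\|\Delta\|_s$ and $\|\ell-\tilde\ell\|_s$ are bounded, and $\|\ell-\tilde\ell\|_0\le e^B\delta$. Thus \eqref{eq:prestab} yields
\[
\|\Delta\|_0^N\le C\delta^{1-\tau}\|\Delta\|_0^{(N-1)(1-\tau)},\qquad\text{and hence}\qquad\|\Delta\|_0^{1+(N-1)\tau}\le C\delta^{1-\tau}.
\]
Finally, $(1-\tau)/(1+(N-1)\tau)\ge1-N\tau=1-\kappa/s$ and $\delta\le e^B$. As $k$ was arbitrary, the lemma follows.
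\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
1. If $p=\tilde p$ near $v$, then $h_v=0$ in \eqref{eq:jets}. Since $\lambda_v\notin\Sigma$, this forces $b(v)=0$. Hence $\tilde V_k(v)=V_k(v)$ for every $k$.

2. By part 1 and continuity, $V=\tilde V$ on $\Omega$. By \eqref{eq:G} the diffeomorphism $G=G_x$ does not depend on $x$, and $\tilde r=G\circ r$. For $l\in E_j$ we have
\[
0=\partial_l\tilde r_j(v)=\nabla G_j(r(v))\cdot\partial_lr(v).
\]
Wherever equation $j$ satisfies the rank condition, $\nabla G_j(r(v))$ is therefore a multiple of $e_j$. By continuity this holds for all $v$. Since $r$ is onto, $G_j(u)=g_j(u_j)$. As $G$ is a diffeomorphism, $g_j$ is onto and $g_j'$ has no zero.

3. The points at which all rank conditions hold form a finite intersection of open dense sets. They are regular by Lemma \ref{lem:regular}, so part 2 applies to every $j$. If $Y$ has the density $p(\cdot,x)$, then $r(Y,x)$ has the density $f$ and $\tilde r(Y,x)=G(r(Y,x))$ has the density $\tilde f$. This gives the last claim.
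\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rates}]
The true structure is admissible in \eqref{eq:estimator}. Hence the conditional density of $\widehat S_n$ differs from $p$ on $K$ by at most $2\|\widehat p_n-p\|_0+\delta_n=O_p(\delta_n)$. The constant in Lemma \ref{lem:stability} does not depend on $\tilde S$, so the lemma can be applied with $\tilde S=\widehat S_n$.
\end{proof}

\end{document}
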